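\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fC}{{\mathfrak C}}
\newcommand{\fD}{{\mathfrak D}}
\newcommand{\fR}{{\mathfrak R}}
\newcommand{\bB}{{\mathbb B}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sap}{\sigma_{\mathrm{ap}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
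\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Commuting Contractions with Rich Spectrum]{Commuting Contractions with Rich Spectrum and No Joint Invariant Subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the Brown--Chevreau--Pearcy theorem, a Hilbert-space contraction whose spectrum contains the unit circle has a nontrivial invariant subspace. We show that the corresponding statement for two commuting contractions is false, and we determine the spectral hypothesis that has to replace it. A compact set $K$ in the closed bidisk forces a joint invariant subspace on every commuting pair of contractions whose Harte spectrum contains $K$ if and only if the part of $K$ in the open bidisk is dominating. Sufficiency is a theorem of Eschmeier, and we prove necessity. In particular, a pair with no nontrivial joint invariant subspace can have the whole topological boundary of the bidisk in its spectrum. The same characterization holds on the polydisk and on the ball in every dimension $d\ge2$, for tuples with a normal boundary dilation. If the dilation is not assumed, no spectral hypothesis of this kind suffices on the ball: for every $d\ge2$ we construct a commuting row contraction whose spectrum is the entire closed ball and which has no nontrivial joint invariant subspace.
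\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

Among the deepest applications of Sz.-Nagy--Foias dilation theory \cite{NF} is the theorem of Brown, Chevreau and Pearcy \cite{BCP2}: {\em a Hilbert-space contraction whose spectrum contains the unit circle has a nontrivial closed invariant subspace.} It was reached in two steps. The first version \cite{BCP1}, based on the technique of Scott Brown \cite{Brown}, required the spectrum to be so large inside the open disk that it determines the norm of every bounded analytic function. Nine years later this was replaced by the condition on the circle alone.

Since two commuting contractions have a unitary dilation \cite{Ando}, one may hope for the same theorem for pairs, with the torus in place of the circle. Ball and Sau \cite{BS} built a functional model for such a pair $(T_1,T_2)$. They showed that its joint invariant subspaces come from those regular factorizations of the characteristic function of $T_1T_2$ which satisfy a compatibility condition. This description does not say when a compatible factorization exists. Existence has been pursued by the Scott Brown technique, and to describe what is known we need some terminology.

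\begin{definition}\label{D:basic}
Throughout, $d\ge2$ and $\Omega$ is either the polydisk $\bD^d$ or the Euclidean ball $\bB_d$. A {\em tuple} is a commuting $d$-tuple of bounded operators on a complex Hilbert space. It is {\em transitive} if it has no nontrivial closed joint invariant subspace.
\begin{enumerate}
\item $\fD(\Omega)$ is the class of tuples $T$ with $\|F(T)\|\le\sup_\Omega\|F\|$ for all matrix polynomials $F$.
\item $\fR$ is the class of {\em row contractions}, the tuples with $\sum_iT_iT_i^*\le I$.
\item The approximate point spectrum $\sap(T)$ is the set of $\lambda\in\bC^d$ with $\inf_{\|x\|=1}\sum_i\|(T_i-\lambda_i)x\|=0$. The {\em Harte spectrum} is $\sigma_H(T)=\sap(T)\cup\{\bar\lambda\colon\lambda\in\sap(T^*)\}$.
\item A set $\Sigma\subset\Omega$ is {\em dominating} if $\sup_\Sigma|f|=\sup_\Omega|f|$ for all $f\in H^\infty(\Omega)$.
\end{enumerate}
\end{definition}

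By Arveson's theorem \cite{Arv2}, $\fD(\bD^d)$ consists of the tuples with a unitary dilation. Likewise $\fD(\bB_d)\subset\fR$ consists of those with a spherical dilation, that is, a normal dilation with spectrum in the sphere. By And\^o's theorem, $\fD(\bD^2)$ is the class of all commuting pairs of contractions.

Eschmeier proved the following for the ball in \cite{E97} and for the polydisk in \cite{E01}: {\em if $T\in\fD(\Omega)$ and $\sigma_H(T)\cap\Omega$ is dominating, then $T$ is not transitive.} Related results are due to Kosiek--Octavio \cite{KO} and Ambrozie--M\"uller \cite{AM}; see \cite{ACHP} for an account of this program. These theorems correspond to the first step \cite{BCP1}, and they leave two questions. Can the second step be taken, so that spectrum on the boundary suffices? And is the dilation needed, or is it enough that $T$ be contractive?

We answer both questions, the second in the case of the ball. The first answer (Theorem \ref{T:dilation}) is that Eschmeier's condition is exactly the right one: {\em a compact set $K\subset\overline\Omega$ lies in the Harte spectrum of some transitive tuple in $\fD(\Omega)$ if and only if $K\cap\Omega$ is not dominating.} Thus the part of $K$ on the boundary, which decides the matter in one variable, is irrelevant in several. In particular, {\em there is a transitive pair of commuting contractions whose joint spectrum contains $\bT^2$}, and even all of $\partial(\bD^2)$. The second answer (Theorem \ref{T:row}) is that {\em there is a transitive row contraction whose joint spectrum is the whole closed ball.} In both examples the prescribed set lies in $\sap(T)$, so they apply to the Taylor spectrum as well. We do not treat the polydisk for $d\ge3$ without the dilation hypothesis.

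\begin{remark}\label{R:credit}
Transitive tuples were not known to exist until very recently. The hyperinvariant subspace problem was answered negatively in \cite{OpenAI}. A Hilbert-space operator with no nontrivial invariant subspace was then constructed in \cite{Claude}; see also \cite{Badea,QD,Lp}. We claim no novelty for the bare existence of transitive tuples. The construction of \cite{Claude} is known to us only at second hand, as a ``coupled-block construction'', and the mechanism of Section \ref{S:doubling} may well overlap with it. No result of these papers is used below. What is new here is transitivity together with the norm and spectral conditions above, a combination which the Brown--Chevreau--Pearcy theorem rules out for a single operator.
\end{remark}

Our tuples are limits of tuples of matrices. At each step the space is doubled, the old space is embedded diagonally, and a small perturbation joins the two halves into a single Jordan chain. The operators that detect transitivity are functions of the tuple. They must remain bounded while further blocks are added to enlarge the spectrum, so they must be represented by functions that are bounded by $1$ on the intended spectrum. This is where $d\ge2$ is used.

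Here is the plan. Section \ref{S:stages} collects facts about the functional calculus and constructs the blocks that enlarge the spectrum. Section \ref{S:doubling} reduces the construction of a transitive tuple to a finite-dimensional property. Sections \ref{S:dilation} and \ref{S:row} verify that property for $\fD(\Omega)$ and for $\fR$, by different methods. Section \ref{S:pairs} returns to pairs of contractions and their functional model.

\section{Functional calculus and finite-dimensional stages}\label{S:stages}

In this section and the next, $\fC$ is either $\fD(\Omega)$ or $\fR$; in the latter case $\Omega=\bB_d$. We write $|z|_\Omega$ for the norm on $\bC^d$ with unit ball $\Omega$, and $\|\cdot\|_\infty$ for the supremum norm on $\Omega$. For tuples on the same space we put $\|S-S'\|=\sum_i\|S_i-S_i'\|$.

\subsection{Strict tuples}
Let $\cL$ be the set of linear forms $\ell$ on $\bC^d$ with $\|\ell\|_\infty\le1$, and let $\nu(S)=\sup_{\ell\in\cL}\|\ell(S)\|$. Then $\nu\le1$ on $\fC$, and $\|\ell(S)-\ell(S')\|\le\|S-S'\|$ for $\ell\in\cL$. Call $S$ {\em strict} if $S/r\in\fC$ for some $0<r<1$. Strict tuples belong to $\fC$ and satisfy $\nu(S)<1$.

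\begin{lemma}\label{L:calculus}
\begin{enumerate}
\item Let $F=\sum_mF_m$ be the homogeneous expansion of a bounded holomorphic matrix function on $\Omega$. If $\nu(S)<1$, then $F(S):=\sum_mF_m(S)$ converges absolutely, and $F\mapsto F(S)$ is multiplicative. If $\nu(S),\nu(S')\le r<1$, then
$$\|F(S)-F(S')\|\le C_r\|F\|_\infty\|S-S'\|,$$
where $C_r$ depends only on $r$ and $d$.
\item Every tuple sufficiently close to a given strict tuple is strict.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\|F_m\|_\infty\le\|F\|_\infty$. Put $b_m=\binom{m+d-1}{d-1}$. On the polydisk, $F_m$ is a sum of $b_m$ monomials with coefficients of norm at most $\|F\|_\infty$. On the ball,
$$F_m(z)=b_m\int F_m(\zeta)\langle z,\zeta\rangle^m\,d\sigma(\zeta),$$
where $\sigma$ is normalized measure on the sphere. In both cases $F_m$ is a combination, of total mass at most $b_m\|F\|_\infty$, of products of $m$ forms from $\cL$. Hence $\|F_m(S)\|\le b_mr^m\|F\|_\infty$ and
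$$\|F_m(S)-F_m(S')\|\le mb_mr^{m-1}\|F\|_\infty\|S-S'\|.$$
Now sum over $m$. Multiplicativity follows by forming Cauchy products.

(2) This is clear for $\fR$. Let $S/r\in\fD(\Omega)$, and fix $s\in(r,1)$. If $\|F\|_\infty\le1$ and $F(0)=0$, the Schwarz lemma gives
$$\|F(S/s)\|\le\sup_{(r/s)\Omega}\|F\|\le r/s.$$
By (1), every $S'$ close enough to $S$ satisfies $\nu(S'/s)<1$ and $\|F(S'/s)\|<1$ for all such $F$ simultaneously.

Let $G$ be a square matrix polynomial with $\|G\|_\infty<1$, and put $A=G(0)$. The M\"obius map
$$m_A(Z)=(I-AA^*)^{-1/2}(Z+A)(I+A^*Z)^{-1}(I-A^*A)^{1/2}$$
preserves the open operator unit ball and has inverse $m_{-A}$. The function $F=m_{-A}\circ G$ is of the kind just considered. Therefore $G(S'/s)=m_{A\otimes I}(F(S'/s))$ is a contraction, and $S'/s\in\fD(\Omega)$.
\end{proof}

Define
$$\|f\|_\fC=\sup\{\|f(S)\|\colon S\text{ strict}\},\qquad \cO=\{f\in H^\infty(\Omega)\colon\|f\|_\fC<\infty\}.$$
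The algebra $\cO$ contains the polynomials, and we have $\|f\|_\infty\le\|f\|_\fC$ and $\|z^\alpha\|_\fC\le1$. For $\fC=\fD(\Omega)$ it is $H^\infty(\Omega)$ with its usual norm. The Fej\'er means $f^{[j]}=\sum_{m<j}(1-m/j)f_m$ are polynomials, and they are averages of the functions $f(e^{i\theta}z)$. Therefore
\begin{equation}\label{Fejer}
\|f^{[j]}\|_\fC\le\|f\|_\fC,\qquad f^{[j]}(S)\to f(S)\ \text{ in norm for every strict }S.
\end{equation}
We shall also use the composition rule $f(\gamma(N))=(f\circ\gamma)(N)$. Here $N$ is a nilpotent matrix, $\gamma$ is holomorphic near $0$ with values in $\Omega$, and $\nu(\gamma(N))<1$. The rule holds for the partial sums of $f$, and these converge locally uniformly.

\subsection{Stages}

\begin{definition}\label{D:stage}
A {\em datum} $(U,a,\cB)$ consists of a connected open set $U\subset\Omega$, a point $a\in\overline U\cap\Omega$, and a set $\cB\subset\cO$ containing $0$, such that
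$$f(a)=0\quad\text{and}\quad\sup_U|f|\le1\qquad(f\in\cB).$$
A {\em stage} is a strict tuple $S$ on a finite-dimensional space such that each $S_i-a_i$ is nilpotent.
\end{definition}

The scalar tuple $aI$ is a stage, and so is any finite direct sum of stages. If $S$ is a stage and $f\in\cB$, then $f(S)$ is nilpotent, as one sees by triangularizing $S$.

\begin{lemma}\label{L:block}
Let $\cP\subset\cB$ be finite, $\lambda\in U$ and $\ep>0$. There are a stage $R$ and a unit vector $v$ such that $\|f(R)\|\le2$ for $f\in\cP$ and $\|(R_i-\lambda_i)v\|\le\ep$ for all $i$.
\end{lemma}

\begin{proof}
The open set $U'=\{z\in\Omega\colon|f(z)|<2\text{ for }f\in\cP\}$ contains the connected set $U\cup\{a\}$, so it contains a path from $a$ to $\lambda$. By Weierstrass approximation there is a polynomial map $\gamma\colon\bC\to\bC^d$ with $\gamma(0)=a$, $\gamma(1)=\lambda$ and $\gamma([0,1])\subset U'$. Compose $\gamma$ with a conformal map of $\bD$ onto a thin rectangle around $[0,1]$ which fixes $0$. We obtain a holomorphic map $g$ from $\bD$ into a compact subset of $U'$, with $g(0)=a$ and $g(\zeta)=\lambda$ for some $\zeta\in\bD$.

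Let $N$ be the backward shift on $\bC^n$, and put $R=g(N)$. The matrix form of von Neumann's inequality gives $\|F(R)\|\le\sup_{g(\bD)}\|F\|$ for matrix polynomials $F$. Thus $R/r\in\fD(\Omega)\subset\fC$ for some $r<1$, and $R$ is a stage. Likewise $\|f(R)\|=\|(f\circ g)(N)\|\le2$ for $f\in\cP$.

Write $g_i(t)-\lambda_i=(t-\zeta)h_i(t)$ with $h_i\in H^\infty(\bD)$, and let $v$ be the normalization of $(1,\zeta,\dots,\zeta^{n-1})$. Then $\|(R_i-\lambda_i)v\|\le|\zeta|^n\sup_\bD|h_i|$, which is at most $\ep$ for large $n$.
\end{proof}

\section{Transitive tuples: a construction by successive doubling}\label{S:doubling}

\subsection{Coupling two nilpotent families}
By a {\em Jordan operator} we mean a nilpotent operator $\tau$ on a finite-dimensional space which has a single Jordan block. The lemma below rests on the familiar degeneration of a filtered module to its associated graded module. For pairs of matrices, a related density theorem that needs no additional summand is due to Baranovsky \cite{Bar}.

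\begin{lemma}\label{L:couple}
Let $(A_1,\dots,A_m)$ and $(B_1,\dots,B_m)$ each be a commuting family of nilpotent operators on a Hilbert space $\cH$ of finite dimension $r\ge2$. There is a finite-dimensional space $\cZ$ with the following property. For every $\ep>0$ there are a Jordan operator $\tau$ on $\cH\oplus\cH\oplus\cZ$ and positive integers $n_1,\dots,n_m$ such that:
\begin{enumerate}
\item $\|\tau^{n_j}-A_j\oplus B_j\oplus0\|\le\ep$ for $j=1,\dots,m$;
\item if $x=(x_1,x_2,x_3)$ and $y=(y_1,y_2,y_3)$ satisfy $x_1\ne0$ and $y_2\ne0$, then $\langle\tau^kx,y\rangle\ne0$ for some $k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n_j=r^{m+1}+r^j$ and $L=r^{m+2}$. Regard $\bC[t]$ as a module over $\bC[w_1,\dots,w_m]$, with $w_j$ acting as multiplication by $t^{n_j}$. By uniqueness of expansions in base $r$, the integers
$$c+\alpha\cdot n\qquad(0\le c<r,\ \alpha\in\mathbb Z_+^m,\ |\alpha|<r)$$
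are distinct and less than $L$. On the other hand, $\alpha\cdot n\ge L$ when $|\alpha|\ge r$. The corresponding monomials therefore form a basis of a submodule of $\bC[t]/(t^L)$.

Let $e_0,\dots,e_{r-1}$ be a basis of $\cH$. Since $A^\alpha=0$ for $|\alpha|\ge r$, the assignment $t^{c+\alpha\cdot n}\mapsto A^\alpha e_c$ is a module map of this submodule onto $(\cH,A)$. Thus $(\cH,A)$ is a subquotient of $\bC[t]/(t^L)$. The same holds for $(\cH,B)$.

Let $X=\bC[t]/(t^{2L})$ and $M=t^LX$. Both $M$ and $X/M$ are isomorphic to $\bC[t]/(t^L)$. Hence there is a chain of submodules $0=X_0\subset\dots\subset X_p=X$ passing through $M$, with one factor $(\cH,A)$ above $M$ and one factor $(\cH,B)$ below $M$. After refinement, all other factors are one-dimensional, and the $w_j$ act on them as zero.

Choose complements $E_l$ of $X_{l-1}$ in $X_l$. Give $X$ an inner product in which the $E_l$ are orthogonal and the two distinguished ones are identified isometrically with $\cH$. Then $X=\cH\oplus\cH\oplus\cZ$, with $A$ on the first summand, and
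\begin{equation}\label{middle}
0\oplus\cH\oplus0\subset M\subset0\oplus\cH\oplus\cZ .
\end{equation}
Multiplication by $t^{n_j}$ is block upper triangular with respect to the $E_l$, and its diagonal part is $A_j\oplus B_j\oplus0$. Let $\tau$ be the conjugate of multiplication by $t$ under $\bigoplus_ls^{-l}I_{E_l}$. This conjugation multiplies the $(l,k)$ block by $s^{k-l}$, so (1) holds for small $s>0$.

The conjugation preserves $M$, so $M=\tau^LX$. If $x_1\ne0$, then $x\notin M$ by \eqref{middle}. Thus $x\in\tau^lX\setminus\tau^{l+1}X$ for some $l<L$, and the vectors $\tau^kx$ with $k\ge1$ span $\tau^{l+1}X\supset M$. If also $y_2\ne0$, then $y$ is not orthogonal to $M$. This proves (2).
\end{proof}

\subsection{Generating data}
Let $X$ act on $\cH$ and $X'$ on $\cH'\supset\cH$. We write $X\prec_\ep X'$ if
$$\|X'h-Xh\|\le\ep\|h\|\quad\text{and}\quad\|X'^*h-X^*h\|\le\ep\|h\|\qquad(h\in\cH).$$
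The errors add when such relations are composed.

\begin{definition}\label{D:generating}
The datum $(U,a,\cB)$ is {\em generating} if the following holds. Let $S$ be a stage on $\cH$, and let $\tau$ be a Jordan operator on $\cH$ with $S_i-a_i\in\tau\bC[\tau]$ for all $i$. Let $\cW\subset\tau\bC[\tau]$ and $\cP\subset\cB$ be finite, and let $\ep>0$. Then there is a stage $S'$ on a space $\cH\oplus\cZ$ such that:
\begin{enumerate}
\item[(G1)] $f(S)\prec_\ep f(S')$ whenever $\|f\|_\fC\le1$;
\item[(G2)] $\|f(S')\|\le\max\{\|f(S)\|,2\}+\ep$ for $f\in\cP$;
\item[(G3)] for each $w\in\cW$ there is $f_w\in\cB$ with $\|f_w(S')-w\oplus0\|\le\ep$.
\end{enumerate}
\end{definition}

\begin{thm}\label{T:criterion}
If $(U,a,\cB)$ is generating, then there is a transitive tuple $T\in\fC$ on a separable infinite-dimensional Hilbert space with $\overline U\subset\sap(T)$. Moreover $T^\alpha\to0$ and $T^{*\alpha}\to0$ strongly as $|\alpha|\to\infty$.
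\end{thm}

The proof occupies the rest of this section.

\subsection{The inductive construction}
Fix points $\lambda^{(n)}\in U$ such that every tail of the sequence is dense in $U$. We construct stages $S^{(n)}$ on spaces $\cH_n$, finite sets $\cF_n\subset\cB$ containing $0$, and numbers $\delta_n>0$. We start from $\cH_1=\bC$, $S^{(1)}=a$ and $\cF_1=\{0\}$. Write $\cP_n=\cF_1\cup\dots\cup\cF_n$, and put
\begin{align}
\Delta_n(x,y)&=\max_{f\in\cF_n}\operatorname{Re}\langle f(S^{(n)})x,y\rangle\ge0\qquad(x,y\in\cH_n),\notag\\
\ep_n&=2^{-n}\min\Big\{\frac1{1+\max_{f\in\cP_n}\|f\|_\fC},\ \frac{\delta_1}{20},\dots,\frac{\delta_{n-1}}{20}\Big\}.\label{eps}
\end{align}
We shall have $\cH_{n+1}=\cH_n\oplus\cH_n\oplus\cZ_n$. We regard $\cH_n$ as a subspace of $\cH_{n+1}$ through the {\em diagonal} isometry $x\mapsto2^{-1/2}(x,x,0)$. The following conditions will hold.
\begin{enumerate}
\item[(i)] $f(S^{(n)})\prec_{\ep_n}f(S^{(n+1)})$ whenever $\|f\|_\fC\le1$.
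\item[(ii)] $\|f(S^{(n+1)})\|<3$ for $f\in\cP_{n+1}$.
\item[(iii)] For any $f,g\in\cF_n$ there is $h\in\cF_{n+1}$ with
$$\|h(S^{(n+1)})-f(S^{(n)})\oplus g(S^{(n)})\oplus0\|\le\ep_n.$$
\item[(iv)] $\Delta_{n+1}(x,y)\ge\delta_n$ whenever $x=(x_1,x_2,x_3)$ and $y=(y_1,y_2,y_3)$ have norm at most $1$ and $\|x_1\|,\|y_2\|\ge1/6$.
\item[(v)] Some unit vector $v_n\in\cH_{n+1}$ satisfies $\|(S_i^{(n+1)}-\lambda_i^{(n)})v_n\|\le\ep_n$ for all $i$.
\end{enumerate}

Suppose that $S=S^{(n)}$, the sets $\cF_1,\dots,\cF_n$ and the numbers $\delta_1,\dots,\delta_{n-1}$ have been chosen, with $\|f(S)\|<3$ for $f\in\cP_n$. Fix $0<\ep\le\ep_n/3$ such that
\begin{equation}\label{room}
\max\{\|f(S)\|,2\}+2\ep<3\qquad(f\in\cP_n).
\end{equation}

\smallskip\noindent{\em Step 1: adding a block.}
Apply Lemma \ref{L:block} to $\cP_n$, $\lambda^{(n)}$ and $\ep$. This gives a stage $R$ on a space $\cK$.

\smallskip\noindent{\em Step 2: doubling and coupling.}
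Apply Lemma \ref{L:couple} on $\cH_n\oplus\cK$ to the finite list of pairs $(A_j,B_j)$ consisting of
\begin{align*}
&\big((S_i\oplus R_i)-a_i,\ (S_i\oplus R_i)-a_i\big)&&(1\le i\le d),\\
&\big(f(S)\oplus0,\ g(S)\oplus0\big)&&(f,g\in\cF_n).
\end{align*}
We obtain a Jordan operator $\tau$ on $\cH'=(\cH_n\oplus\cK)\oplus(\cH_n\oplus\cK)\oplus\cZ$. We regroup this space as $\cH_n\oplus\cH_n\oplus\cZ'$. Denote the powers of $\tau$ belonging to the listed pairs by $S_i^\circ-a_i$ and $w_{f,g}$, respectively.

The tuple $S^\circ$ can be made as close as we wish to the stage
$$\widetilde S=(S\oplus R)\oplus(S\oplus R)\oplus aI.$$
By Lemma \ref{L:calculus} we may therefore arrange the following:
\begin{itemize}
\item $S^\circ$ is a stage;
\item $\|f(S^\circ)-f(\widetilde S)\|\le\ep$ whenever $f\in\cP_n$ or $\|f\|_\fC\le1$;
\item $\|w_{f,g}-f(S)\oplus g(S)\oplus0\|\le\ep$ for $f,g\in\cF_n$.
\end{itemize}

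Let $\cW$ consist of the $w_{f,g}$ together with the operators $\omega\tau^k/\|\tau^k\|$, where $\omega^4=1$ and $1\le k<\dim\cH'$. By part (2) of Lemma \ref{L:couple} and compactness, there is $\delta_n>0$ such that
\begin{equation}\label{created}
\max_{w\in\cW}\operatorname{Re}\langle wx,y\rangle\ge2\delta_n
\end{equation}
for all $x,y$ in the closed unit ball of $\cH'$ with $\|x_1\|,\|y_2\|\ge1/6$. Here $x_1$ and $y_2$ are the components in the first and second copies of $\cH_n$.

\smallskip\noindent{\em Step 3: generating.}
Apply Definition \ref{D:generating} to $S^\circ$, $\tau$, $\cW$ and $\cP_n$, with tolerance $\min\{\ep,\delta_n\}$. Call the resulting stage $S^{(n+1)}$, and put $\cF_{n+1}=\{0\}\cup\{f_w\colon w\in\cW\}$.

The diagonal copy of $\cH_n$ reduces $\widetilde S$, and the restriction is $S$. So (i) follows from Step 2 and (G1). For $f\in\cP_n$, condition (ii) follows from Step 2, (G2) and \eqref{room}. For $f=f_w$ it follows from (G3) and \eqref{room}, because
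$$\|w\|\le\max\big\{1,\max_{f\in\cF_n}\|f(S)\|\big\}+\ep.$$
Condition (iii) holds with $h=f_{w_{f,g}}$. Condition (iv) follows from \eqref{created} and (G3). For (v), take the vector of Lemma \ref{L:block} in the first copy of $\cK$, and use Step 2 and (G1) with $f=z_i$. This completes the construction.

\subsection{Persistence of the lower bound}
The number $\delta_n$ may be extremely small. What matters is that later steps neither destroy the lower bound nor shrink by much the region on which it holds. We regard $\Delta_k$ as a function of $u=(x,y)\in\cH_k\times\cH_k$, where $\|u\|^2=\|x\|^2+\|y\|^2$.

\begin{lemma}\label{L:persist}
Let $x_0,y_0\in\cH_n$ be unit vectors, and let $u_0=2^{-1/2}(x_0,y_0)$. For all $k>n$ and $u\in\cH_k\times\cH_k$,
$$\Delta_k(u)\ge\delta_n\Big(|\langle u,u_0\rangle|^2-\tfrac{19}{20}\|u\|^2\Big).$$
\end{lemma}

\begin{proof}
Put $\theta_k=\frac9{10}+\sum_{n<j<k}\ep_j/\delta_n$. By \eqref{eps}, $\theta_k\le\frac{19}{20}$. We prove the inequality with $\theta_k$ in place of $\frac{19}{20}$, by induction on $k$.

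Let $k=n+1$. Since $\Delta_k$ is nonnegative and homogeneous of degree two, we may assume that $\|u\|=1$ and $|\langle u,u_0\rangle|^2\ge\frac9{10}$. For a suitable unimodular $\omega$ we then have
$$\|u-\omega u_0\|^2\le2-2\sqrt{9/10}<1/9.$$
In $\cH_{n+1}\times\cH_{n+1}$ we have $u_0=\frac12\big((x_0,x_0,0),(y_0,y_0,0)\big)$. Hence $\|x_1\|,\|y_2\|\ge\frac12-\frac13=\frac16$. Now (iv) gives $\Delta_{n+1}(u)\ge\delta_n$, which suffices.

For the inductive step, write $u=\big((x_1,x_2,x_3),(y_1,y_2,y_3)\big)\in\cH_{k+1}\times\cH_{k+1}$. Put $u_1=(x_1,y_1)$ and $u_2=(x_2,y_2)$. Choose $f,g\in\cF_k$ attaining $\Delta_k(u_1)$ and $\Delta_k(u_2)$, respectively. By (iii),
$$\Delta_{k+1}(u)\ge\Delta_k(u_1)+\Delta_k(u_2)-\ep_k\|u\|^2 .$$
Since $u_0$ lies on the diagonal,
$$|\langle u,u_0\rangle|^2=\tfrac12\big|\langle u_1,u_0\rangle+\langle u_2,u_0\rangle\big|^2\le|\langle u_1,u_0\rangle|^2+|\langle u_2,u_0\rangle|^2 .$$
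Also $\|u_1\|^2+\|u_2\|^2\le\|u\|^2$. Adding the inequalities for $u_1$ and $u_2$ now gives the one for $u$, with $\theta_{k+1}=\theta_k+\ep_k/\delta_n$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{T:criterion}]
Let $\cH$ be the completion of $\bigcup_k\cH_k$, let $P_k$ be the projection onto $\cH_k$, and put $\eta_k=\sum_{j\ge k}\ep_j$. For $f\in\cO$, the operators $f(S^{(k)})P_k$ have norm at most $\|f\|_\fC$. By (i), they and their adjoints converge strongly. The limit $\Phi(f)$ satisfies
\begin{equation}\label{limit}
f(S^{(k)})\prec_{\eta_k\|f\|_\fC}\Phi(f),\qquad\|\Phi(f)\|\le\|f\|_\fC .
\end{equation}
Thus $\Phi$ is a unital homomorphism on $\cO$. The tuple $T$ defined by $T_i=\Phi(z_i)$ belongs to $\fC$, since the defining norm inequalities pass to strong limits.

By (v), $\|(T_i-\lambda_i^{(n)})v_n\|\le\eta_n$. Therefore $\overline U\subset\sap(T)$. Next apply \eqref{limit} to $f=z^\alpha$. As each $S^{(k)}$ is strict, we find that $T^\alpha$ and $T^{*\alpha}$ tend strongly to $0$.

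In the same way, \eqref{Fejer} and \eqref{limit} show that $f^{[j]}(T)\to\Phi(f)$ strongly. Indeed, for $x\in\cH_k$ we have
$$\limsup_j\|f^{[j]}(T)x-\Phi(f)x\|\le2\eta_k\|f\|_\fC\|x\|,$$
and $k$ may be taken arbitrarily large. So every invariant subspace of $T$ is invariant under every $\Phi(f)$.

Suppose that $\cM$ is a nontrivial invariant subspace of $T$. Choose unit vectors $x\in\cM$ and $y\perp\cM$. For $f\in\cF_k$ we have $\langle\Phi(f)x,y\rangle=0$. We also have $\|\Phi(f)\|\le3$ by (ii), and $\eta_k\|f\|_\fC\le2^{1-k}$ by \eqref{eps}. Hence
$$\Delta_k(P_kx,P_ky)\le2^{1-k}+3\|x-P_kx\|+3\|y-P_ky\|\longrightarrow0 .$$
On the other hand, let $u=(x,y)$. For large $n$ there are unit vectors $x_0,y_0\in\cH_n$ so close to $x,y$ that $|\langle u,u_0\rangle|^2>\frac{19}{20}\|u\|^2$. Lemma \ref{L:persist} then gives $\liminf_k\Delta_k(P_kx,P_ky)>0$. This contradiction shows that $T$ is transitive.
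\end{proof}

\section{Tuples with a normal boundary dilation}\label{S:dilation}

\begin{thm}\label{T:dilation}
Let $\Omega=\bD^d$ or $\bB_d$ with $d\ge2$, and let $K\subset\overline\Omega$ be compact. The following are equivalent:
\begin{enumerate}
\item every $T\in\fD(\Omega)$ with $K\subset\sigma_H(T)$ has a nontrivial closed joint invariant subspace;
\item $K\cap\Omega$ is dominating.
\end{enumerate}
If {\rm(2)} fails, there is a transitive $T\in\fD(\Omega)$ on a separable infinite-dimensional space with $K\cup\partial\Omega\subset\sap(T)$, such that $T^\alpha\to0$ and $T^{*\alpha}\to0$ strongly as $|\alpha|\to\infty$.
\end{thm}

The implication (2)$\Rightarrow$(1) is the theorem of Eschmeier \cite{E97,E01} quoted in the Introduction. For the rest, we construct a generating datum with $K\cup\partial\Omega\subset\overline U$.

\subsection{A connected sublevel set}

\begin{lemma}\label{L:connect}
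Let $|p|_\Omega=|q|_\Omega=r\in(0,1)$. There is a holomorphic function $\psi\colon\Omega\to\bD$, with $\psi(0)\ge r^4$, which vanishes on a connected subset of $\Omega$ containing $p$ and $q$.
\end{lemma}

\begin{proof}
On the polydisk, choose $i$ and $j$ with $|p_i|=|q_j|=r$. Take the slices $\{z_i=p_i\}$ and $\{z_j=q_j\}$. If $i=j$, take also a slice $\{z_k=r\}$ with $k\ne i$. The union of these slices is connected. It is the zero set of a product of at most three Blaschke factors, each normalized to have the value $r$ at the origin.

On the ball, choose $c$ with $|c|_\Omega=r$ such that $\langle p,c\rangle$ and $\langle q,c\rangle$ are real. This imposes only two real linear conditions on $c$. There is an orthonormal basis of $\bC^d$ in which $p$ and $c$ have real coordinates. In these coordinates put $Q(z)=\sum_jz_j^2$, so that $|Q|<1$ on the ball. The function $(r^2-Q)/(1-r^2Q)$ has the value $r^2$ at the origin. It vanishes on the real sphere of radius $r$, which is connected and contains $p$ and $c$. Multiply it by the corresponding function for $q$ and $c$.
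\end{proof}

\begin{proposition}\label{P:sublevel}
Suppose that $\Sigma\subset\Omega$ is not dominating. Then there are a connected open set $U\subset\Omega$, a point $a\in\overline U\cap\Omega$ and a function $\varphi\in H^\infty(\Omega)$ such that
$$\Sigma\cup\partial\Omega\subset\overline U,\qquad|\varphi|<1\text{ on }U,\qquad\varphi(a)=1,\qquad d\varphi(a)\ne0.$$
\end{proposition}

\begin{proof}
We may assume that $\Sigma\ne\emptyset$. Choose $\varphi_0\in H^\infty(\Omega)$ and $b\in\Omega$ with $\sup_\Sigma|\varphi_0|<1<|\varphi_0(b)|$. Put $O=\{|\varphi_0|<1\}$.

No component of $O$ is relatively compact in $\Omega$. Indeed, let $z$ lie in such a component. The zero set of $\varphi_0-\varphi_0(z)$ in that component would be nonempty and compact, which is impossible for $d\ge2$. So each component meets the sphere $\{|z|_\Omega=r\}$ for all $r$ close to $1$.

Fix one component $O_1$. Let $E_1,E_2,\dots$ be a list of all the components of $O$, together with the radii ending at a countable dense subset of $\partial\Omega$. Choose $r_j$ close to $1$, and choose points $p_j\in O_1$ and $q_j\in E_j$ of norm $r_j$. Let $\psi_j$ and $C_j\ni p_j,q_j$ be the function and the connected set given by Lemma \ref{L:connect}. By the Schwarz--Pick lemma,
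$$|1-\psi_j(z)|\le\frac{1+|z|_\Omega}{1-|z|_\Omega}\,(1-r_j^4).$$
Take $\sum_j(1-r_j)$ small enough. Then $\varphi_1=\varphi_0\prod_j\psi_j$ is a bounded holomorphic function with $|\varphi_1(b)|>1$.

The set $C=O\cup\bigcup_jC_j$ is connected and contains $\Sigma$, and $|\varphi_1|<1$ on $C$. Since $r_j\to1$, the points $q_j\in C$ accumulate at every point of $\partial\Omega$.

By Sard's theorem there is $c\in(1,|\varphi_1(b)|)$ such that $c^2$ is a regular value of $|\varphi_1|^2$. Let $U$ be the component of $\{|\varphi_1|<c\}$ containing $C$. As $b\notin U$, the set $U$ has a boundary point $a$ in $\Omega$. There $|\varphi_1(a)|=c$ and $d\varphi_1(a)\ne0$. Put $\varphi=\varphi_1/\varphi_1(a)$.
\end{proof}

\subsection{The generating property}

\begin{proposition}\label{P:genD}
Let $U$, $a$ and $\varphi$ be as in Proposition \ref{P:sublevel}. Let $\cB$ consist of all $f\in H^\infty(\Omega)$ with $f(a)=0$ and $\sup_U|f|\le1$. Then $(U,a,\cB)$ is generating for $\fC=\fD(\Omega)$.
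\end{proposition}

\begin{proof}
Let $S,\tau,\cW,\cP,\ep$ be as in Definition \ref{D:generating}, and let $m=\dim\cH$. Write $S=\gamma(\tau)$, where $\gamma$ is a polynomial map with $\gamma(0)=a$. Choose $\xi\in\bC^d$ with $d\varphi(a)\xi\ne0$. Take $\cZ=\{0\}$ and
$$S_i'=S_i+s\,\xi_i\tau .$$
For small $s$, Lemma \ref{L:calculus} shows that $S'$ is a stage satisfying (G1) and (G2). We may choose $s$ so that, in addition, $\beta=d\varphi(a)(\gamma'(0)+s\xi)\ne0$. By the composition rule,
$$\varphi(S')-I\in\beta\tau+\tau^2\bC[\tau].$$
Hence $\varphi(S')-I$ generates the algebra $\tau\bC[\tau]$. So each $w\in\cW$ equals $p(\varphi(S'))$ for some polynomial $p$ with $p(1)=0$.

It remains to make $p$ small on the disk without changing $p(\varphi(S'))$. Put
$$e_k(t)=1-\Big(1-\Big(\frac{1+t}2\Big)^k\Big)^m .$$
Since $e_k-1$ vanishes to order $m$ at $1$, we have $e_k(\varphi(S'))=I$. On $\overline\bD$ we have $|e_k|\le1+2^m$, and $e_k\to0$ uniformly outside each neighborhood of $1$. As $p(1)=0$, it follows that $pe_k\to0$ uniformly on $\overline\bD$. For large $k$, the function $f_w=(pe_k)\circ\varphi$ therefore belongs to $\cB$, and $f_w(S')=w$.
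\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dilation}]
Suppose that (2) fails. Apply Proposition \ref{P:sublevel} to $\Sigma=K\cap\Omega$, so that $K\cup\partial\Omega\subset\overline U$. Proposition \ref{P:genD} and Theorem \ref{T:criterion} then give the required tuple, and (1) fails.
\end{proof}

\section{Row contractions with full spectrum}\label{S:row}

\begin{thm}\label{T:row}
For every $d\ge2$ there are commuting operators $T_1,\dots,T_d$ on a separable Hilbert space, with no nontrivial closed joint invariant subspace, such that
$$T_1T_1^*+\dots+T_dT_d^*\le I\qquad\text{and}\qquad\sap(T)=\overline{\bB}_d .$$
\end{thm}

Here we must take $U=\bB_d$, so the argument of Section \ref{S:dilation} is not available. Instead we use the failure of von Neumann's inequality for row contractions, as exhibited by the Drury--Arveson space \cite{Drury,Arv3}.

\subsection{Two estimates in the Drury--Arveson space}
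In $H^2_d$ the monomials are orthogonal, with $\|z^\alpha\|^2=\alpha!/|\alpha|!$, and the multiplication tuple $M_z$ is a row contraction. Put
$$V(z)=d^{d/2}z_1\cdots z_d.$$
By the inequality of the arithmetic and geometric means, $|V|\le1$ on $\bB_d$.

\begin{lemma}\label{L:DA}
\begin{enumerate}
\item For each fixed $\alpha$, we have $\|z^\alpha V^n\|_{H^2_d}\to\infty$ as $n\to\infty$.
\item For each polynomial $f$, the norm of $M_f$ on the closed span of the monomials of degree at least $n$ has upper limit at most $\|f\|_\infty$ as $n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Stirling's formula,
$$\|z^\alpha V^n\|^2=d^{dn}\frac{\prod_i(n+\alpha_i)!}{(dn+|\alpha|)!}\sim d^{-|\alpha|-1/2}(2\pi n)^{(d-1)/2}.$$

(2) On homogeneous polynomials of degree $k$, the norm of $H^2_d$ is $c_k=\binom{k+d-1}{d-1}^{1/2}$ times the norm of $L^2(\sigma)$. Hence $M_{z_i}$ is unitarily equivalent to $M_{z_i}\Lambda$ on the Hardy space of the sphere, where $\Lambda$ multiplies the part of degree $k$ by $c_{k+1}/c_k$. The unitary preserves degrees and does not depend on $i$. Now $c_{k+1}/c_k\to1$, and $M_f$ has norm at most $\|f\|_\infty$ on the Hardy space. The assertion follows.
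\end{proof}

\subsection{Adjoining a relation}
We shall enlarge a given stage so that a high power of $V$ acts as $\tau$. The idea of forcing a high power of an operator to imitate a prescribed operator comes from Read's constructions \cite{Read}; see also \cite{GR}. Here this must be done within the class of row contractions.

\begin{proposition}\label{P:genR}
Let $\cB$ be the set of polynomials $f$ with $f(0)=0$ and $\|f\|_\infty\le1$. Then $(\bB_d,0,\cB)$ is generating for $\fC=\fR$.
\end{proposition}

\begin{proof}
Let $S,\tau,\cW,\cP,\ep$ be as in Definition \ref{D:generating}, and let $m=\dim\cH$. Then $\tau^m=0$, and $S^\alpha=0$ for $|\alpha|\ge m$. For $w\in\cW$ write $w=q_w(\tau)$, where $q_w$ is a polynomial with $q_w(0)=0$. After replacing $\tau$ by a large multiple of itself, we may assume that $|q_w|\le1$ on $\overline\bD$ for all $w$. We make the following choices in order.
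\begin{itemize}
\item Choose $\kappa\in(0,1/4)$ with $8\kappa<\ep/2$ and $8\kappa\|w\|<\ep/2$ for $w\in\cW$.
\item Choose $s>0$ with $\|q_w(s\tau)\|<\ep/2$ for $w\in\cW$. Since $\tau$ is nilpotent, there is an invertible $G$ on $\cH$ with $G\tau=s\tau G$.
\item By Lemma \ref{L:DA}(2), choose $L$ such that, for $f\in\cP$, the operator $M_f$ has norm at most $2$ in degrees $\ge dL$.
\item Put $\eta=\kappa/(\|V^L\|_{H^2_d}\|G\|)$.
\item By Lemma \ref{L:DA}(1), choose $N\ge m$ so large that
\begin{equation}\label{N}
\sum_{|\alpha|<m}\ \sum_{k=1}^{m-1}\frac{\|\tau^kG^{-1}\|}{\|z^\alpha V^{kN+L}\|_{H^2_d}}\le\kappa\eta .
\end{equation}
\end{itemize}

\smallskip\noindent{\em Step 1: a semi-invariant subspace.}
Let $\cK\subset H^2_d\otimes\cH$ be spanned by the $\cH$-valued monomials with degree between $dL$ and $m+d(mN+L)$. Let $R$ be the compression of $M_z\otimes I$ to $\cK$. It is a nilpotent row contraction, and $\|f(R)\|\le2$ for $f\in\cP$. On $\cH\oplus\cK$ put
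$$\widetilde S=S\oplus R,\qquad\widetilde\tau=\tau\oplus(I\otimes s\tau).$$
For an $\cH$-valued polynomial $F=\sum_\alpha z^\alpha F_\alpha$, define
$$E(F)=\sum_\alpha S^\alpha F_\alpha,\qquad Y(F)=P_\cK(V^LGF),\qquad\Pi F=E(F)\oplus\eta Y(F).$$
Then $\Pi(z_iF)=\widetilde S_i\,\Pi F$ and $\Pi(\tau F)=\widetilde\tau\,\Pi F$. Let $\Gamma$ be the range of $\Pi$, and put
$$\Gamma_0=\{\Pi F\colon F=(V^N-\tau)F'\text{ for some $\cH$-valued polynomial }F'\}.$$
Both spaces are invariant under $\widetilde S$ and $\widetilde\tau$, and $(V(\widetilde S)^N-\widetilde\tau)\Gamma=\Gamma_0$.

Let $\cE=\Gamma\ominus\Gamma_0$, and write $X_\cE$ for the compression of an operator $X$ to $\cE$. Compression to $\cE$ is multiplicative on the algebra generated by $\widetilde S$ and $\widetilde\tau$. So $\widetilde S_\cE$ is a commuting nilpotent row contraction, and
\begin{equation}\label{relation}
V(\widetilde S_\cE)^N=\widetilde\tau_\cE .
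\end{equation}

\smallskip\noindent{\em Step 2: $\cE$ nearly contains $\cH$.}
Taking $F$ to be a constant $h\in\cH$, we see that $\operatorname{dist}(h,\Gamma)\le\kappa\|h\|$.

Next let $F=(V^N-\tau)F'$ and $|\alpha|<m$. Denote by $F_{\alpha,k}$ and $F'_{\alpha,k}$ the coefficients of $z^\alpha V^{kN}$ in $F$ and $F'$. Then
$$F_{\alpha,k}=F'_{\alpha,k-1}-\tau F'_{\alpha,k},$$
where the first term is absent for $k=0$ because $N\ge m$. Multiply by $\tau^k$ and sum over $0\le k<m$. The sum telescopes, and since $\tau^m=0$ we get
$$F_{\alpha,0}=-\sum_{k=1}^{m-1}\tau^kF_{\alpha,k}.$$
By orthogonality of the monomials, for $k<m$ we have
$$\|z^\alpha V^{kN+L}\|_{H^2_d}\,\|GF_{\alpha,k}\|\le\|Y(F)\|.$$
Since $E(F)=\sum_{|\alpha|<m}S^\alpha F_{\alpha,0}$ and $\|S^\alpha\|\le1$, inequality \eqref{N} gives $\|E(F)\|\le\kappa\eta\|Y(F)\|$. Thus $\|P_\cH P_{\Gamma_0}\|\le\kappa$.

Together the two estimates give $\|h-P_\cE h\|\le2\kappa\|h\|$ for $h\in\cH$. Let $J\colon\cH\to\cE$ be the isometry in the polar decomposition of $P_\cE|_\cH$, and let $\iota$ be the inclusion of $\cH$ in $\cH\oplus\cK$. Then $\|J-\iota\|\le4\kappa$. For any operator $X=X_1\oplus X_2$ on $\cH\oplus\cK$ it follows that
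$$\|X_\cE J-JX_1\|\le\|X(J-\iota)\|+\|(\iota-J)X_1\|\le8\kappa\|X\|.$$
The same estimate holds for $X^*$. Identify $\cH$ with $J\cH$, so that $\cE=\cH\oplus\cZ$. We have shown that
\begin{equation}\label{near}
X_1\prec_{8\kappa\|X\|}X_\cE .
\end{equation}

\smallskip\noindent{\em Step 3: the new stage.}
Put $S'=\rho\widetilde S_\cE$, with $\rho<1$ close to $1$. This is a stage.

Let $\|f\|_\fC\le1$. Then $f(S')$ is the compression of the contraction $f(\rho S)\oplus f(\rho R)$. By \eqref{near}, $f(\rho S)\prec_{8\kappa}f(S')$. By Lemma \ref{L:calculus}, $f(\rho S)\to f(S)$ as $\rho\to1$, uniformly in such $f$. This gives (G1).

For $f\in\cP$ we have $\|f(\widetilde S_\cE)\|\le\max\{\|f(S)\|,2\}$. So (G2) holds for $\rho$ near $1$.

Finally, put $f_w=q_w(V^N)$, which belongs to $\cB$. By \eqref{relation}, $f_w(\widetilde S_\cE)$ is the compression of
$$q_w(\widetilde\tau)=\iota w\iota^*+\big(0\oplus(I\otimes q_w(s\tau))\big).$$
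Consequently
$$\|f_w(\widetilde S_\cE)-JwJ^*\|\le8\kappa\|w\|+\|q_w(s\tau)\|<\ep ,$$
and (G3) holds for $\rho$ near $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:row}]
Proposition \ref{P:genR} and Theorem \ref{T:criterion} give a transitive $T\in\fR$ with $\overline{\bB}_d\subset\sap(T)$. The opposite inclusion holds because $\nu(T)\le1$.
\end{proof}

\begin{remark}
By Eschmeier's theorem, this tuple has no spherical dilation. Its adjoint is also transitive and has Harte spectrum $\overline{\bB}_d$. So the dilation hypothesis cannot be dropped under the convention $\sum_iT_i^*T_i\le I$ either.
\end{remark}

\section{Invariant subspaces for pairs of commuting contractions}\label{S:pairs}

We close with the case of the bidisk. Each operator in the algebra generated by our pair has invariant subspaces, although the operators have none in common. Let $A(\bD^2)$ denote the bidisk algebra.

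\begin{corollary}\label{C:pair}
There is a transitive pair $(T_1,T_2)$ of commuting contractions with $\partial(\bD^2)\subset\sap(T_1,T_2)$ and with the following properties.
\begin{enumerate}
\item The map $f\mapsto f(T_1,T_2)$ is an isometric representation of $A(\bD^2)$, and every operator in its range has a nontrivial invariant subspace.
\item Each of $T_1$, $T_2$ and $T_1T_2$ is a reflexive contraction of class $C_{00}$ with spectrum $\overline\bD$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{T:dilation} with $K=\partial(\bD^2)$. Let $f\in A(\bD^2)$. No nonempty level set of $f$ is a compact subset of $\bD^2$, so $f(\partial(\bD^2))=f(\overline\bD^2)$. Every point of this set is an approximate eigenvalue of $f(T_1,T_2)$.

Now apply And\^o's inequality to the functions $h\circ f$, where $h$ is rational with poles off $f(\overline\bD^2)$. It shows that $f(\overline\bD^2)$ is the spectrum of $f(T_1,T_2)$ and is a spectral set for this operator. In particular, the representation is isometric. By Agler's theorem \cite{Agler}, an operator on an infinite-dimensional Hilbert space whose spectrum is a spectral set has a nontrivial invariant subspace. This proves (1).

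The three operators in (2) are of class $C_{00}$ by Theorem \ref{T:dilation}. We have just seen that their spectrum is $\overline\bD$, so their $H^\infty$ functional calculi are isometric. Such contractions are reflexive by the Brown--Chevreau theorem \cite{BC}.
\end{proof}

\begin{remark}
Let $\Theta$ be the characteristic function of $T=T_1T_2$ for this pair. It is inner from both sides. By \cite{BS}, the pair is unitarily equivalent to the compression of two pencils $M_{G_1^*+zG_2}$ and $M_{G_2^*+zG_1}$ to the coinvariant subspace $H^2(\cD_{T^*})\ominus\Theta H^2(\cD_T)$.

The function $\Theta(z)$ is not invertible at any point of the disk, and $\Theta$ has enough regular factorizations to make $T$ reflexive. Nevertheless, suppose that $\Theta=\Theta''\Theta'$ with inner factors, and that the range of $M_{\Theta''}$ is invariant under both pencils. Then $\operatorname{Ran}M_{\Theta''}\ominus\operatorname{Ran}M_\Theta$ is jointly invariant, so one of the two factors is a unitary constant. Thus the compatibility condition of \cite{BS} can exclude every nontrivial regular factorization, even for a pair whose spectrum contains the whole boundary of the bidisk.
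\end{remark}

\end{document}
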